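\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\N}{\mathbf{N}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ab}{\operatorname{ab}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

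\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[lemma]{}

\numberwithin{equation}{section}

\begin{document}
\title[Zero-cycles on products of hyperelliptic curves]{Zero-cycles on products of hyperelliptic curves over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Colliot-Th\'el\`ene's conjecture on the Albanese kernel for all products of elliptic and hyperelliptic curves over a $p$-adic field with $p$ odd, whatever their reduction. More generally, for any $p$, the factors may be semistable curves or covers of the projective line with geometric monodromy of order prime to $p$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
The object of this paper is to prove a decomposition
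\begin{equation}\label{eq1}
T(X)\simeq(\text{divisible group})\oplus(\text{finite group}).
\end{equation}
Here $k$ is a finite extension of $\Q_p$, $X=C_1\times\dots\times C_r$ is a product of smooth, projective, geometrically connected $k$-curves, $T(X)$ is the kernel of the Albanese map on the degree zero part of $CH_0(X)$, and each $C_j$ is of one of the following two types:
\begin{itemize}
\item[(I)] it has a finite $k$-morphism to $\P^1$ whose geometric monodromy group has order prime to $p$;
\item[(II)] it has semistable reduction.
\end{itemize}

For $p$ odd, all elliptic and all hyperelliptic curves are of type (I). For any $p$, so are the curves of gonality $<p$ and the curves $y^m=f(x)$ with $p\nmid m$. Type (I) involves no hypothesis on the reduction: the Jacobian may be supersingular, and wild inertia may act on its prime-to-$p$ torsion through an arbitrarily large group.

That \eqref{eq1} holds for every smooth projective $k$-variety is a conjecture of Colliot-Th\'el\`ene \cite[1.4]{ct95}, in the form given to it by Raskind and Spiess \cite[Conj. 3.5.4]{rs}. Its prime-to-$p$ part is a theorem of Saito and Sato \cite{ss}, completed in \cite{ct11}. At $p$, Raskind and Spiess treated the products of curves whose Jacobians have a mixture of good ordinary and split multiplicative reduction \cite[Th. 1.1]{rs}. Gazaki and Leal treated the products of elliptic curves with good or split multiplicative reduction, at most one being supersingular \cite[Th. 1.2]{gl}. Some surfaces related to these products are dealt with in \cite{glo,gr}. The proofs in \cite{rs,gl} describe $T(X)$ by Somekawa's $K$-groups \cite{som} and then use only the projection formula. As Gazaki and Leal point out, this does not seem to suffice even for two supersingular elliptic curves. We use rational equivalences on curves instead, and obtain the analogue of \eqref{eq1} for Somekawa's groups as a consequence (Corollary \ref{c2}).

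We do not prove the conjecture for arbitrary products of curves. For instance, when $p=2$, hyperelliptic curves which are not semistable are not covered in general.

The main point is that $CH_0(X)$ is generated by closed points of bounded degree; compare \cite{ct05}, where such a bound is the source of a finiteness theorem for linear groups. No regular model of $X$ is used, and for wildly ramified curves we do not know that one exists. The proof has three steps:
\begin{enumerate}
\item Bound the degrees for those points which come from a fixed regular $\Z_p$-scheme, not necessarily proper. This is Proposition \ref{p3}.
\item Move an arbitrary sequence of closed points so that it accumulates at an Abhyankar valuation, which has a regular centre on some model. This gives the bound on $X$ (Theorem \ref{t1}), and is the only place where (I) and (II) are used.
\item Show that $T(X)$ has no nonzero homomorphism to $\Z_p$, and deduce \eqref{eq1}. This is done in Proposition \ref{p4} and Theorem \ref{t2}.
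\end{enumerate}

In step (1), the use of transversal divisors on models is classical (see \cite{gll}). The idea of lowering the degree of a point over a finite field by means of a curve of controlled complexity and Weil's estimates is borrowed from Deligne \cite{del}. The compactness argument in step (2) is a version of Zariski's.

\section{Arithmetic surfaces and transversal divisors}

\begin{para}
For a finite extension $L$ of $\Q_p$, we write $\sO_L$ for its ring of integers and $e(L)$, $f(L)$ for its ramification index and residue degree over $\Q_p$. In this section and the next one, $X$ is any proper $\Q_p$-scheme. For a $\Q_p$-morphism $x:\Spec L\to X$, we set $[x]=x_*(1)\in CH_0(X)$. This is a multiple of the class of a closed point of degree $\le e(L)f(L)$ over $\Q_p$.
\end{para}

\begin{para}\label{s2.2}
By an \emph{arithmetic surface} we mean a normal integral scheme $\sD$, flat and quasi-projective over $\Z_p$, with one-dimensional generic fibre and nonempty special fibre. Let $Y$ be its reduced special fibre. A closed point $y\in Y$ is \emph{simple} if $\sD$ and $Y$ are regular at $y$. A \emph{transversal divisor} at such a point is an effective Cartier divisor $E$, finite over $\Z_p$, such that $E\cap Y=y$ as schemes. Then $E=\Spec\sO_L$ for some $L$ with residue field $\kappa(y)$, and a local equation of $Y$ gives a uniformiser of $L$. So $e(L)$ is the multiplicity in the special fibre of the component through $y$.

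Transversal divisors exist at every simple point. Indeed, complete an equation of $Y$ to a regular system of parameters by an element $g$. Since $\Z_p$ is henselian, $\sO_{\sD,y}/g$ is finite over $\Z_p$, and its spectrum is a transversal divisor.
\end{para}

\begin{lemma}\label{l1}
Let $\sD$ be a projective arithmetic surface, $\sI$ the ideal of $Y$ and $\Sigma$ a set of simple points. Suppose that
\begin{itemize}
\item[(i)] the points of $\Sigma$ generate $\Pic(Y)$;
\item[(ii)] there is a finite subset $H\subset\Sigma$ such that $H^1(\sD,\sL\otimes\sI/p\sI)=0$ for every invertible sheaf $\sL$ with $\sL|_Y\simeq\sO_Y(H)$.
\end{itemize}
Then $\Pic(\sD)$ is generated by transversal divisors at points of $\Sigma$.
\end{lemma}

\begin{proof}
Let $\sL$ be an invertible sheaf. By (i), after twisting it by such divisors we may assume $\sL|_Y\simeq\sO_Y(H)$. By (ii) and Nakayama's lemma, $H^1(\sD,\sL\otimes\sI)=0$. Hence the canonical section of $\sO_Y(H)$ lifts to a section of $\sL$. The divisor of this section meets $Y$ in the reduced scheme $H$. It is therefore finite over $\Z_p$, and its connected components are transversal divisors at the points of $H$.
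\end{proof}

\begin{para}\label{s2.4}
Until the end of this section, $\sU$ is a regular arithmetic surface with a $\Q_p$-morphism $\sU[1/p]\to X$, and $E\simeq\Spec\sO_L$ is a closed subscheme of $\sU$. We write $[E]$ for the class of $\Spec L\to X$.

There is a projective arithmetic surface $\sD$ containing $\sU$ as an open subset which meets all components of $Y$. To get it, normalise a projective closure of $\sU$, and contract the components of the special fibre which miss $\sU$; this is possible over a henselian base \cite[\S 6.7, Prop. 4]{blr}. The generic fibre $D$ of $\sD$ is a smooth projective curve, so it maps to $X$. We get a homomorphism
\[\Pic(\sD)\to\Pic(D)\to CH_0(X)\]
which sends the Cartier divisor $E$ to $[E]$.
\end{para}

\begin{prop}\label{p1}
Let $Z$ be a finite set of closed points of the special fibre of $\sU$. Then $[E]$ is a $\Z$-linear combination of classes of transversal divisors of $\sU-Z$.
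\end{prop}

\begin{proof}
Let $\Sigma$ be the set of simple points of $\sU-Z$. It contains all but finitely many closed points of $Y$, which gives (i) of Lemma \ref{l1}. On a projective curve over a field, a given coherent sheaf has no $H^1$ after tensoring with any invertible sheaf whose degree on each irreducible component is large enough. So (ii) holds as soon as $H$ has enough points on each component of $Y$.
\end{proof}

We also need a quantitative version. In it, degrees and dimensions are taken over $\F_p$ or $\Q_p$ unless otherwise stated.

\begin{prop}\label{p2}
For every $c\ge1$ there is an integer $f_0$, depending only on $c$ and $p$, with the following property. Let $f\ge f_0$. Suppose that the special fibre of $\sU$ is $\mu Y^\circ$, where $Y^\circ$ is a smooth connected curve with field of constants $\F_q$ and smooth completion $\tilde Y$, and that
\[\mu\le c,\quad [\F_q:\F_p]\le c,\quad h^1(D,\sO_D)\le f^c,\quad \deg(\tilde Y-Y^\circ)\le f^c.\]
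Then $[E]$ is a $\Z$-linear combination of classes of transversal divisors at points of $Y^\circ$ of degree $<f$.
\end{prop}

\begin{proof}
The curve $Y$ is integral, with normalisation $\tilde Y$. The sheaves
\[\sF_j=\sO_\sD(-jY)/\sO_\sD(-(j+1)Y)\]
are torsion-free of rank one on $Y$, and $\sF_\mu\simeq\sF_0=\sO_Y$. If $s$ is a nonzero global section of $\sF_j$, then $s^\mu/p^j$ is a nonzero global section of $\sO_Y$. So the ratio of two such sections lies in $\F_q$, and $\chi(\sF_j)\le h^0(\sF_j)\le c$. On the other hand,
\[\sum_{j=0}^{\mu-1}\chi(\sF_j)=\chi(\sO_\sD/p)=\chi(\sO_D)\ge-f^c.\]
Hence $\chi(\sF_j)\ge-G$ for $0\le j\le\mu$, where $G=f^c+c^2$. In particular, the genus $g$ of $\tilde Y$ is at most $G+1$, and $\delta=\dim H^0(\sO_{\tilde Y}/\sO_Y)$ is at most $G+c$.

Let $\fm$ be the sum of the conductor of $\tilde Y\to Y$ and of the reduced divisor $\tilde Y-Y^\circ$. The conductor has degree $\le2\delta$ \cite[Ch. IV, no. 11]{serre}, so $M=2g+\deg\fm$ is bounded by a polynomial in $f$. The ray class group $\Cl_\fm(\tilde Y)$ surjects onto $\Pic(Y)$.

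Let $\Sigma$ be the set of closed points of $Y^\circ$ of degree $<f$. Let $n$ be the largest integer such that $q^{n+1}<p^f$, so that $q^n\ge p^{f-2c}$. For $f$ large, Weil's estimate gives
\begin{equation}\label{eq2}
\#Y^\circ(\F_{q^n})\ge q^n-Mq^{n/2}>\max(Mq^{n/2},2G),
\end{equation}
and similarly $Y^\circ(\F_{q^{n+1}})\ne\emptyset$. Thus $\Sigma$ contains two points with coprime degrees over $\F_q$. The subgroup of $\Cl_\fm(\tilde Y)$ generated by $\Sigma$ then has an element of degree $1$ over $\F_q$, and has finite index. If it were proper, it would be killed by a character $\psi$ of finite order which is nontrivial on the classes of degree $0$. Weil's theorem for the $L$-function of $\psi$ gives
\[\Big|\sum_{y\in Y^\circ(\F_{q^n})}\psi(N_{\F_{q^n}/\F_q}\,y)\Big|\le Mq^{n/2}.\]
All terms of this sum equal $1$, contradicting \eqref{eq2}. So (i) of Lemma \ref{l1} holds.

For (ii), take $H=\Sigma$; by \eqref{eq2}, $\deg H>2G$. The sheaf $\sL\otimes\sI/p\sI$ has a filtration with quotients $\sF_j(H)$, $1\le j\le\mu$. If $H^1(Y,\sF_j(H))$ were nonzero, duality would give an injection $\sF_j(H)\to\omega_Y$ with cokernel of finite length. This would imply
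\[\deg H-G\le\chi(\sF_j(H))\le\chi(\omega_Y)=-\chi(\sO_Y)\le G,\]
which is false.
\end{proof}

\section{Regular charts and points of bounded degree}

\begin{para}\label{s3.1}
A \emph{chart} is a regular, flat, finitely generated $\Z_p$-algebra $S$ with a factorisation
\[p=\epsilon\,a_1^{\nu_1}\cdots a_m^{\nu_m}\qquad(\epsilon\in S^*,\ a_j\in S,\ \nu_j\ge1)\]
such that, at each point of $\Spec S$, the $a_j$ which vanish there are part of a regular system of parameters. We set $\nu=\sum\nu_j$.

Fix a chart $S$ and a $\Q_p$-morphism $\Spec S[1/p]\to X$. An \emph{integral point} of $S$, or of an $S$-algebra, is a $\Z_p$-algebra homomorphism $x$ to some $\sO_L$. It has a class $[x]\in CH_0(X)$.
\end{para}

\begin{lemma}\label{l2}
The class of an integral point $x:S\to\sO_L$ is a $\Z$-linear combination of classes of integral points $S\to\sO_{L'}$ with $e(L')\le\nu$.
\end{lemma}

\begin{proof}
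Write $\sO_L=W[\varpi]$, where $W$ is unramified over $\Z_p$ and $\varpi$ is a uniformiser. Let $y$ be the closed point of $\Spec(S\otimes W)$ below the closed point of $\Spec\sO_L$. Choose $z_1,\dots,z_d\in S\otimes W$ forming a regular system of parameters at $y$ and including the $a_j$ which vanish at $y$. Write $z_i(x)=\alpha_i(\varpi)$ with $\alpha_i\in tW[t]$. Consider the closed subscheme $\sV$ of $\Spec(S\otimes W)[t,s]$ given by
\[z_i=\alpha_i(t)+s\qquad(1\le i\le d).\]

At $y'=(y,0,0)$, the scheme $\sV$ is regular of dimension $2$, with parameters $t,s$. In its local ring, $p$ is the product of a unit and of $\nu$ elements of the form $\alpha_i(t)+s$, each of which is prime. So a small neighbourhood $\sU$ of $y'$ in $\sV$ is a regular arithmetic surface whose special fibre has all its multiplicities $\le\nu$. The point $x$, together with $t\mapsto\varpi$ and $s\mapsto0$, defines a closed immersion $\Spec\sO_L\to\sU$. We conclude by Proposition \ref{p1} and \S\ref{s2.2}.
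\end{proof}

\begin{prop}\label{p3}
There is an integer $N$ such that the class of every integral point of $S$ lies in the subgroup of $CH_0(X)$ generated by the closed points of degree $\le N$.
\end{prop}

\begin{proof}
By Lemma \ref{l2}, we need only consider points $x:S\to\sO_L$ with $e(L)\le\nu$. Let $n_j$ be the normalised valuation of $a_j(x)$. Then $\mu=\sum n_j\nu_j$ equals $e(L)$. There are finitely many possibilities for $(n_j)$, and we fix one. The point $x$ extends to
\[S'=S[t,b_1^{\pm1},\dots,b_m^{\pm1}]/(a_j-t^{n_j}b_j)_{1\le j\le m}\]
in such a way that $t$ goes to a uniformiser $\varpi$. Call an integral point with this last property \emph{primitive}.

In $S[t,b^{\pm1}]$, the elements $t$ and $a_j-t^{n_j}b_j$ are part of a regular system of parameters wherever they all vanish. Therefore $S'$ is regular along $t=0$, this locus is a divisor smooth over $\F_p$, and $p$ is a unit times $t^\mu$. Cover this divisor by finitely many affine open subsets of $\Spec S'$ on which it has \'etale coordinates. Replacing $\Spec S'$ by one of them, we get $z_1,\dots,z_d\in S'$ inducing an \'etale morphism
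\[z:\Spec S'/t\to\A^d_{\F_p}.\]
It suffices to show that, if $f=f(L)$ is large enough in terms of $S'$ and the $z_i$, the class of a primitive point $x:S'\to\sO_L$ is a combination of classes of primitive points of smaller residue degree.

Let $\theta\in\sO_L$ lift a generator of the residue field. The $\theta^a\varpi^b$ with $0\le a<f$ and $0\le b<\mu$ form a $\Z_p$-basis of $\sO_L$. Thus $z_i(x)=\alpha_i(\theta,\varpi)$, where $\alpha_i\in\Z_p[\Theta,t]$ has degree $\le f+\mu$. Let $\sV\subset\Spec S'[\Theta]$ be given by
\[z_i=\alpha_i(\Theta,t)\qquad(1\le i\le d).\]
Its subscheme $t=0$ is the pull-back of $z$ along a morphism $\A^1_{\F_p}\to\A^d_{\F_p}$, hence is a smooth curve. Counting equations, we see that $\sV$ is regular of dimension $2$ at the closed points of this curve. The point $x$, together with $\Theta\mapsto\theta$, defines a closed subscheme $E\simeq\Spec\sO_L$ of $\sV$. Let $Y^\circ$ be the connected component of the curve $t=0$ which meets $E$. It has an open neighbourhood $\sU$ in $\sV$ which is a regular arithmetic surface with special fibre $\mu Y^\circ$.

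Let us check the hypotheses of Proposition \ref{p2}, with $c$ independent of $x$. The degree of $Y^\circ\to\A^1$ is bounded by the maximal cardinality of a geometric fibre of $z$. This bounds the field of constants. Next, embed $\Spec S'[\Theta]$ in a fixed affine space. Then $\sV$ is cut out by fixed equations and $d$ further equations of degree $O(f)$. By B\'ezout's inequality, the irreducible components of its two fibres have degree $O(f^d)$. So $\deg(\tilde Y-Y^\circ)=O(f^d)$ and $h^1(D,\sO_D)=O(f^{2d})$.

For $f$ large, $[x]=[E]$ is therefore a combination of classes of transversal divisors at points of $Y^\circ$ of degree $<f$. These define primitive points of $S'$, since $t$ is an equation of $Y^\circ$.
\end{proof}

\section{Discs and Abhyankar valuations}

\begin{para}\label{s4.1}
From now on, curves over $k$ are smooth, projective and geometrically connected. Finite extensions of $k$ are taken inside $\bar k\subset\C_p$, and $v$ is the valuation with $v(p)=1$.

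We say that a curve $C$ \emph{has enough discs} if there are a finite set $\Phi$ of finite $k$-morphisms $C\to\P^1$ and a nonempty finite set $B\subset\bar k$ with the following property. For every $x\in C(\bar k)$ outside a finite \emph{exceptional set}, there is $z\in\Phi$ such that $z(x)\notin B\cup\{\infty\}$ and such that, over $\C_p$, the map $z$ has an analytic section through $x$ on every closed disc of $\A^1$ which contains $z(x)$ and misses $B$.

This property is preserved by finite extensions of $k$.
\end{para}

\begin{lemma}\label{l3}
Curves of type {\rm(I)} or {\rm(II)} have enough discs.
\end{lemma}

\begin{proof}
For type (I), let $\Phi$ consist of the given morphism and let $B$ contain its finite branch points. Over $\C_p$, a finite \'etale Galois cover of a closed disc with group of order prime to $p$ is trivial \cite[Th. 6.3.2]{ber}. Apply this to the Galois closure of $C_{\C_p}\to\P^1$.

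For type (II), take $B=\{0\}$, so that the discs to be considered have radius $<|z(x)|$. Choose a regular semistable model. Cover its smooth locus by finitely many open subsets with \'etale maps $z$ to $\A^1_{\sO_k}$, and put these $z$ in $\Phi$. If $x$ specialises into one of them, Hensel's lemma gives sections on all discs of radius $<1$, and $|z(x)|\le1$.

For each node, add to $\Phi$ a regular system of parameters $z_1,z_2$ at this node. The completed local ring there is $W[[z_1,z_2]]/(F-\pi)$. Here $W$ is unramified over $\sO_k$, $\pi$ is a uniformiser of $k$, and $F\in(z_1,z_2)^2$ has a quadratic part with invertible discriminant. Suppose that $x$ specialises to the node, and let $\lambda$ be one of $z_1(x),z_2(x)$ with maximal absolute value. The gradient of $F$ at $x$ has norm $|\lambda|$; say $|\partial_2F(x)|=|\lambda|$. Then
\[\lambda^{-2}\big(F(z_1(x)+\lambda u_1,z_2(x)+\lambda u_2)-\pi\big)\]
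has integral coefficients and no constant term, and its coefficient of $u_2$ is a unit. Its vanishing defines $u_2$ as an integral power series in $u_1$. So $z_1$ has sections through $x$ on all discs of radius $<|\lambda|$, and $|z_1(x)|\le|\lambda|$.
\end{proof}

The next lemma pushes a point as close as we wish to the boundary of its disc.

\begin{lemma}\label{l4}
Let $C$ have enough discs, let $x\in C(L)$ be a non-exceptional point and let $\eta>0$. There are $z\in\Phi$ and $\beta\in B$, with $z(x)\ne\beta,\infty$, such that the class of $x$ in $CH_0(C_L)$ is a $\Z$-linear combination of classes $[x']$ of points $x'\in C(L')$, with $L'/L$ finite, satisfying
\[z(x')-\beta=(z(x)-\beta)(1+\tau),\qquad0<v(\tau)<\eta.\]
\end{lemma}

\begin{proof}
Take $z$ as in \S\ref{s4.1}, and let $\beta$ be a point of $B$ nearest to $b=z(x)$. Let $m>1/\eta$ be an integer and $M/L$ a totally ramified extension of degree $m$. Choose $d\in M$ with
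\[0<v(d)-v(b-\beta)\le1/m,\]
and set $u=(z-b)/d$. The disc $|u|\le1$ misses $B$. In its inverse image in $C_M$, the connected component of $x$ is smooth, and it is geometrically connected because it has a rational point. Since it has a section over $\C_p$, it maps isomorphically to the disc.

Let $R$ be the integral closure of $\sO_M[u]$ in $M(C)$. It is finite over $\sO_M[u]$. Its $p$-adic completion $\hat R$ is normal by excellence, and $\hat R[1/p]$ is the affinoid algebra of the above inverse image. Hence $\hat R$ has a direct factor $\sO_M\langle u\rangle$, through which $x$ factors. So $\Spec R$ has a regular open subset $\sU$ which contains the closure of $x$, and whose reduced special fibre is the affine line with coordinate $u$.

Apply Proposition \ref{p1}, with $Z$ the origin of this line. It expresses the class of $x$ in $CH_0(C_M)$ in terms of points $x'$ at which $u$ is a unit. These satisfy the required condition, with $\tau=d\,u(x')/(b-\beta)$. Pushing down to $C_L$, we get the assertion for $m[x]$. It holds likewise for $(m+1)[x]$, hence for $[x]$.
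\end{proof}

\begin{para}\label{s4.4}
We now use valuations of arbitrary rank, extending the $p$-adic valuation of $\Q_p$. For such a valued field $F$, let $\ab(F)$ be the sum of the rational rank of the value group and of the transcendence degree of the residue field over $\F_p$. It does not change under algebraic extensions, and Abhyankar's inequality reads
\[\ab(F)\le\trdeg(F/\Q_p)+1.\]
If $F$ is finitely generated over $\Q_p$ and equality holds, the valuation is called \emph{Abhyankar}.
\end{para}

\begin{lemma}\label{l5}
Let $F\subset\Omega'\subset\Omega$ be valued fields, with $\ab(F)$ finite. Let $c\in\Omega'^*$ and $\tau\in\Omega^*$. Suppose that $v(\tau)>0$, and that all multiples of $v(\tau)$ are smaller than all positive elements of $v(\Omega'^*)$. Then $w=c(1+\tau)$ satisfies $\ab(F(w))>\ab(F)$.
\end{lemma}

\begin{proof}
We may assume that $w^n/a$ is a unit for some $n\ge1$ and $a\in F^*$, and that its residue is algebraic over the residue field of $F$; otherwise there is nothing to prove. Let $P$ be a monic polynomial over the valuation ring of $F$ lifting the minimal polynomial of this residue. Expand
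\[P(w^n/a)=P\big((c^n/a)(1+\tau)^n\big)=\sum_jq_j\tau^j.\]
The $q_j$ are integral elements of $\Omega'$. The leading one is a unit, and $q_0$ is not. If $j\ge1$ is the least index for which $q_j$ is a unit, the sum has value $jv(\tau)$. No nonzero multiple of this value lies in $v(F^*)$.
\end{proof}

\begin{thm}\label{t1}
Let $X=C_1\times\dots\times C_r$, where the $C_j$ have enough discs. Then $CH_0(X)$ is generated by closed points of bounded degree.
\end{thm}

\begin{proof}
Let $\Phi_j,B_j$ be the data of \S\ref{s4.1} for $C_j$, and let $k'$ be a finite extension of $k$ containing all the $B_j$. Let $G_i$ be the subgroup of $CH_0(X)$ generated by the closed points of degree $\le i$ over $\Q_p$. Suppose that $G_i\ne CH_0(X)$ for all $i\ge1$.

Fix $i$, and take $x\in X(L)$ with $[x]\notin G_i$. Keeping all coordinates but the $j$-th one fixed, we get a morphism $C_{j,L}\to X$. So any relation in $CH_0(C_{j,L})$ expressing the $j$-th coordinate of $x$ in terms of other points gives a relation expressing $[x]$, and one of its terms lies outside $G_i$. In this way we first arrange that no coordinate of $x$ is exceptional. We then apply Lemma \ref{l4} to the $r$ coordinates in turn. The outcome is a tower $L_{i,0}\subset\dots\subset L_{i,r}=L_i$, a point $x_i\in X(L_i)$ with $[x_i]\notin G_i$, and elements $z_j\in\Phi_j$, $\beta_j\in B_j$ such that
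\begin{gather*}
z_j(x_i)-\beta_j=c_{ij}(1+\tau_{ij}),\qquad c_{ij}\in(L_{i,j-1}k')^*,\quad\tau_{ij}\in L_{i,j}k',\\
0<i\,v(\tau_{ij})<1/e(L_{i,j-1}k').
\end{gather*}

Choose a nonprincipal ultrafilter on the set of indices $i$; the words ``almost all'' will refer to it. The $z_j$ and $\beta_j$ are the same for almost all $i$. Let $\Omega_j$ be the ultraproduct of the valued fields $L_{i,j}k'$, and let $w_j\in\Omega_j$ be the class of $(z_j(x_i)-\beta_j)_i$. Lemma \ref{l5} applies to $w_j$ and to the fields
\[k'(w_1,\dots,w_{j-1})\subset\Omega_{j-1}\subset\Omega_j.\]
By induction on $j$, we get
\begin{equation}\label{eq3}
\ab(k'(w_1,\dots,w_r))\ge r+1.
\end{equation}

Take a projective $\Z_p$-scheme with generic fibre $X$. Each $x_i$ extends to an $\sO_{L_i}$-point, and almost all of these points lie in the same affine open subset $\Spec A_0$. They define a homomorphism from $A_0$ to the ultraproduct $\sO\subset\Omega_r$ of the $\sO_{L_i}$. Let $A$ be its image and $K$ the field of fractions of $A$. Then $K$ is the residue field of a point of $X$, so $\trdeg(K/\Q_p)\le r$. Moreover $Kk'$ contains the $w_j$. By \eqref{eq3}, the valuation of $K$ is Abhyankar.

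By Proposition \ref{pA}, there is a chart $S$ with $A\subset S\subset\sO$. The map $A_0\to S$ gives a morphism $\Spec S[1/p]\to X$. As $S$ is finitely presented over $A_0$, the inclusion $S\subset\sO$ comes from homomorphisms $S\to\sO_{L_i}$, defined for almost all $i$ and inducing the $x_i$. By Proposition \ref{p3}, there is an $N$ such that $[x_i]\in G_N$ for almost all $i$. Taking such an $i\ge N$, we reach a contradiction.
\end{proof}

\begin{cor}\label{c1}
For $X$ as in Theorem \ref{t1} and every $n\ge1$, the groups $CH_0(X)/n$ and $T(X)/n$ are finite.
\end{cor}

\begin{proof}
Let $J_j$ be the Jacobian of $C_j$. For $L/k$ finite, $J_j(L)$ is a compact $p$-adic Lie group, hence the product of a finite group and a free $\Z_p$-module of finite rank. If $X(L)\ne\emptyset$, we have $\Pic(C_{j,L})\simeq\Z\oplus J_j(L)$, which is finite modulo $n$. The class in $CH_0(X_L)$ of a point of $X(L)$ is the exterior product of the classes of its coordinates. So $X(L)$ has finite image in $CH_0(X)/n$. Since $k$ has finitely many extensions of bounded degree, Theorem \ref{t1} gives the first assertion.

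The Albanese variety of $X$ is $\prod J_j$, and $\Pic^0(C_j)$ injects into $J_j(k)$. Thus
\begin{equation}\label{eq4}
T(X)=\ker\Big(CH_0(X)\to\prod_j\Pic(C_j)\Big).
\end{equation}
The torsion subgroup of $CH_0(X)/T(X)$ is therefore finite, and the second assertion follows from the first.
\end{proof}

\section{The decomposition}

\begin{para}\label{s5.1}
Let $X=C_1\times\dots\times C_r$ be any product of curves with a $k$-point $o=(o_j)$. Replacing the $j$-th coordinate by $o_j$ induces an idempotent endomorphism $\pi_j$ of $CH_0(X)$. These idempotents commute, so
\[CH_0(X)=\bigoplus_{I\subset\{1,\dots,r\}}P_I,\qquad P_I=\prod_{j\in I}(1-\pi_j)\prod_{j\notin I}\pi_j\ CH_0(X).\]
We have $P_\emptyset=\Z$ and $P_{\{j\}}=J_j(k)$, and \eqref{eq4} gives $T(X)=\bigoplus_{|I|\ge2}P_I$. The component in $P_I$ of the class of a point of $X(L)$ has the form
\begin{equation}\label{eq5}
\Tr_{L/k}(a_1\times\dots\times a_r),\qquad a_j\in J_j(L)\ \ (j\in I),\quad a_j=o_j\ \ (j\notin I),
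\end{equation}
where $\Tr_{L/k}$ is the push-forward from $X_L$. All elements \eqref{eq5} lie in $P_I$, and they generate it.
\end{para}

\begin{prop}\label{p4}
For $X$ as in \S\ref{s5.1}, every homomorphism $\phi:T(X)\to\Z_p$ is zero.
\end{prop}

\begin{proof}
We show that $\phi$ kills \eqref{eq5} when $|I|\ge2$. Say $1,2\in I$. Fix $L$ and $a_3,\dots,a_r$, and define $\psi:CH_0((C_1\times C_2)_L)\to\Z_p$ by
\[\psi(\zeta)=\phi\big(\Tr_{L/k}\big(((1-\pi_1)(1-\pi_2)\zeta)\times a_3\times\dots\times a_r\big)\big).\]
For an abelian variety $J$ over $L$, the logarithm identifies $J(L)$ modulo torsion with a lattice in $\Lie J$, and every additive map from this lattice to $\Z_p$ is $\Z_p$-linear. Hence
\[\psi(a_1\times a_2)=b(\log a_1,\log a_2)\qquad(a_1\in J_1(L),\ a_2\in J_2(L))\]
for a $\Q_p$-bilinear form $b$ on $\Lie J_{1,L}\times\Lie J_{2,L}$. We must show that $b=0$.

Choose a smooth ample curve $D\subset(C_1\times C_2)_L$ through $o'=(o_1,o_2)$, and let $J$ be its Jacobian. By the Lefschetz theorem, the induced map
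\[(h_1,h_2):\Lie J\to\Lie J_{1,L}\times\Lie J_{2,L}\]
is surjective. The composition of $\psi$ with $J(L)\to CH_0((C_1\times C_2)_L)$ is $\ell\circ\log$ for some $\Q_p$-linear form $\ell$. For $x=(x_1,x_2)\in D(L)$, we have
\[\psi(x-o')=\psi\big((x_1-o_1)\times(x_2-o_2)\big).\]
Thus the polynomial function
\[Q(\xi)=b(h_1\xi,h_2\xi)-\ell(\xi)\]
on the $\Q_p$-vector space $\Lie J$ vanishes at $\log(x-o')$ for all $x\in D(L)$. It is enough to prove that $Q=0$, since the vanishing of its quadratic part gives $b=0$.

Let $s\in L(D)$ be a local parameter at $o'$. Near $o'$, the coordinates of $\log(x-o')$ are convergent series $I_1,\dots,I_g\in sL[[s]]$, the primitives of a basis of regular differentials on $D$. Let $\sigma$ run through the embeddings of $L$ in $\bar\Q_p$. Over $\bar\Q_p$, we may write $Q$ as a polynomial in the $\sigma$-conjugates of the coordinates of $\xi$. The $\sigma$ form a basis of the linear forms on $L\otimes_{\Q_p}\bar\Q_p$. So the vanishing of $Q$ for all small $s\in L$ gives an identity
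\[Q\big((I_i^\sigma(s_\sigma))_{i,\sigma}\big)=0\]
of formal power series in independent variables $s_\sigma$.

For a given $\sigma$, the series $I_1^\sigma,\dots,I_g^\sigma$ are algebraically independent over $\bar\Q_p$. Indeed, a field isomorphism $\bar\Q_p\simeq\C$ turns them into the Taylor series of the abelian integrals of a compact Riemann surface. By analytic continuation, a polynomial relation between them vanishes on the period lattice, which is Zariski dense in $\C^g$. Since the $s_\sigma$ are independent variables, the whole family $(I_i^\sigma(s_\sigma))_{i,\sigma}$ is algebraically independent. Hence $Q=0$.
\end{proof}

\begin{thm}\label{t2}
Let $X$ be a product of $k$-curves having enough discs, for example of curves of type {\rm(I)} or {\rm(II)}. Then $T(X)$ is the direct sum of a divisible group and a finite group.
\end{thm}

\begin{proof}
Suppose first that $X(k)\ne\emptyset$, and write $T=T(X)$. By Theorem \ref{t1}, $T$ is generated by elements \eqref{eq5} with $L$ in a finite set of fields. Let $n\ge1$ kill the torsion of all the corresponding groups $J_j(L)$. The $nJ_j(L)$ are then divisible by every integer prime to $p$, and so is $nT$.

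By Corollary \ref{c1}, the $p$-adic completion of $T$ is a finitely generated $\Z_p$-module. By Proposition \ref{p4}, it is finite. So $p^aT=p^{a+1}T$ for some $a$, and $p^anT$ is divisible.

In general, choose $k_1/k$ finite with $X(k_1)\ne\emptyset$, and $N\ge1$ such that $NT(X_{k_1})$ is divisible. Its image $\Delta$ in $T(X)$ is divisible and contains $N[k_1:k]\,T(X)$. By Corollary \ref{c1}, $\Delta$ has finite index in $T(X)$. Being divisible, it is a direct summand.
\end{proof}

\begin{cor}\label{c2}
Let $r\ge2$, and let $J_1,\dots,J_r$ be the Jacobians of curves of type {\rm(I)} or {\rm(II)} having a $k$-point. Then Somekawa's group $K(k;J_1,\dots,J_r)$ is the direct sum of a divisible group and a finite group. For $p$ odd, this applies to arbitrary elliptic curves.
\end{cor}

\begin{proof}
By \cite[Cor. 2.4.1]{rs}, this group is a direct summand of the Albanese kernel of the product of the curves. So it has a divisible subgroup of finite index.
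\end{proof}

\appendix

\section{Uniformising Abhyankar valuations}

\begin{para}
Local uniformisation of Abhyankar valuations is due to Knaf and Kuhlmann \cite{kk}. In mixed characteristic their statement has a hypothesis on the value group which is not satisfied in our situation. See \cite{cut} and Datta's appendix to \cite{datta} for further results. We include a proof of the precise form we need, without any claim of novelty. It rests on three facts.
\begin{itemize}
\item[a)] A finitely generated extension of $\Q_p$ with an Abhyankar valuation is defectless. This is a case of the generalised stability theorem \cite[Th. 1.1]{kuh}.
\item[b)] In a finitely generated totally ordered abelian group, any finite set of nonnegative elements lies in the monoid generated by some basis consisting of positive elements \cite[Lemma 4.2]{kk}.
\item[c)] A noetherian local ring of multiplicity one whose completion is a domain is regular \cite[Th. 40.6]{nag}.
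\end{itemize}
We write $\mult$ for the Hilbert--Samuel multiplicity, and use its elementary properties \cite[\S14]{mat}.
\end{para}

\begin{prop}\label{pA}
Let $K$ be a finitely generated extension of $\Q_p$ with an Abhyankar valuation $v$, with valuation ring $V$. Every finitely generated $\Z_p$-subalgebra $A$ of $V$ is contained in a chart $S\subset V$.
\end{prop}

\begin{proof}
Choose $t_1=p,t_2,\dots,t_m\in K^*$ whose values form a $\Q$-basis of $v(K^*)\otimes\Q$, and $u_1,\dots,u_n\in V$ lifting a transcendence basis of the residue field $\kappa$. Then $K$ is finite over the rational function field $K_0=\Q_p(t_2,\dots,t_m,u)$. The value group of $K_0$ is $\Gamma_0=\bigoplus\Z v(t_j)$ and its residue field is $\F_p(u)$. Put
\[\Gamma=v(K^*),\qquad e=[\Gamma:\Gamma_0],\qquad f=[\kappa:\F_p(u)].\]
By a), the henselisations satisfy $[K^h:K_0^h]=ef$. For $\alpha\in\Gamma_0$, let $t^\alpha$ be the Laurent monomial in the $t_j$ with value $\alpha$. Choose also a homomorphism $s:\Gamma\to K^*$ splitting $v$.

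By b), the bases $\gamma=(\gamma_1,\dots,\gamma_m)$ of $\Gamma$ with positive entries form a directed set, for the inclusion of the monoids they generate. We only consider those for which $P_\gamma=\Gamma_0\cap\sum\N\gamma_j$ contains $v(p)$. The toric $\Z_p$-algebra $\Z_p[u][t^\alpha:\alpha\in P_\gamma]$ is finitely generated and normal. Let $R$ be its localisation at the centre of $v$. The maximal ideal of $R$ is generated by the $t^\alpha$ with $\alpha\in P_\gamma-\{0\}$, its residue field is $\F_p(u)$, and $\dim R=m$ by the dimension formula.

Let $\fq=(t^{e\gamma_1},\dots,t^{e\gamma_m})\subset R$. This ideal contains $t^\alpha$ as soon as some coordinate of $\alpha\in P_\gamma$ in the basis $\gamma$ is $\ge e$. There are $[\Gamma_0:e\Gamma]=e^{m-1}$ other elements $\alpha$ in $P_\gamma$. Ordering them by size, we get a filtration of $R/\fq$ whose quotients have length $\le1$. Hence $\fq$ is a parameter ideal and
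\begin{equation}\label{eqA}
\mult(\fq)\le\operatorname{length}(R/\fq)\le e^{m-1}.
\end{equation}

Every element of $K_0^*$ is a quotient of two finite sums $\sum c_\alpha t^\alpha$, where the $\alpha$ are distinct and the $c_\alpha\in\Z_p[u]$ are not divisible by $p$. For large $\gamma$, each of these sums is a monomial times a unit of $R$. So the union of the rings $R$ is $V\cap K_0$. Let $R'$ be the normalisation of $R$ in $K$, which is finite over $R$, and let $\Lambda$ be the localisation of $R'$ at the centre of $v$. The union of the $R'$ is the integral closure of $V\cap K_0$ in $K$, and the union of the $\Lambda$ is $V$. We may therefore choose $\gamma$ so large that
\begin{itemize}
\item[(i)] $\Lambda$ contains $A$ and has residue field $\kappa$;
\item[(ii)] $s(\alpha)/t^\alpha\in\Lambda^*$ for all $\alpha\in\Gamma_0$;
\item[(iii)] the extensions of $v|_{K_0}$ to $K$ have distinct centres on $R'$.
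\end{itemize}

The henselisation $\Lambda^h$ is a direct factor of $R'\otimes_RR^h$. By (iii), $\Lambda^h\otimes_{R^h}K_0^h$ is the factor $K^h$ of $K\otimes_{K_0}K_0^h$. Thus $\Lambda^h$ is finite of generic rank $ef$ over the domain $R^h$, with residual degree $f$. It follows that
\[\mult(\fq\Lambda)=e\,\mult(\fq).\]
Put $a_j=s(\gamma_j)$. By (ii), $a_j^e$ is a unit times $t^{e\gamma_j}$. So $a_j\in\Lambda$ by normality, and $\fa=(a_1,\dots,a_m)$ is a parameter ideal with $\mult(\fq\Lambda)=e^m\mult(\fa)$. Now \eqref{eqA} gives $\mult(\fa)=1$.

The ring $\Lambda$ is excellent and normal, so its completion is a domain. By c), it is regular. Then $\Lambda/\fa$ has length $\mult(\fa)=1$, so the $a_j$ form a regular system of parameters. By (ii) again, $p$ is a unit times a monomial in the $a_j$. Finally, $\Lambda$ is a localisation of a finitely generated $\Z_p$-subalgebra of $V$ containing $A$. Inverting a suitable element outside the centre of $v$, we obtain a chart.
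\end{proof}

\end{document}
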